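# Min-sum hypergraph partitioning and submodular k-partition are polynomial for every fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that, for every fixed $k$, partitions the ground set of an arbitrary submodular function into $k$ nonempty parts of minimum total value. This was known only for $k\le5$, and for $k\le 6$ when the function is symmetric. In particular, min-sum hypergraph $k$-partition is polynomial for every fixed $k$, with no bound on the rank. The algorithm also handles constant lower bounds on the sizes of the parts.

## 1. Introduction

Let $V$ be a set of $n$ elements, and let $f:2^V\to\mathbb R$ be submodular and given by a value oracle. *Submodular $k$-partition* [ZNI] asks for a partition of $V$ into nonempty sets $V_1,\dots,V_k$ minimizing $\sum_i f(V_i)$. When $f$ is the cut function of a hypergraph, this is *min-sum hypergraph $k$-partition*.

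Even for graphs, the problem is NP-hard when $k$ is part of the input [GH]. It is also NP-hard for $k=3$ if each part must contain a prescribed terminal [DJPSY]. Whether the general, symmetric and min-sum hypergraph problems are polynomial for every fixed $k$ has been a long-standing question; see [CE, CC, BCW].

### Previous results

- **General $f$.** The case $k=2$ reduces to submodular function minimization. Okumoto, Fukunaga and Nagamochi [OFN] solved $k=3$. Hirayama, Liu, Makino, Shi and Xu [HLMSX] solved $k=4$. Liu, Shi and Xu [LSX] solved $k=5$ in November 2026.
- **Symmetric $f$, and min-sum hypergraph partition.** The best result is $k\le6$ [LSX], obtained through a reduction of Chandrasekaran and Chekuri. Queyranne announced an algorithm for symmetric $f$ and all fixed $k$ in 1999, but the claim was retracted (see [CC]). A preprint of Hidaka [H] makes a related claim, but the later literature lists the problem as open [CC, BCW].
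- **All fixed $k$.** Polynomial algorithms were known for graph $k$-cut [GH], for hypergraph $k$-cut (randomized [CXY], deterministic [CC]), and for min-sum partition of hypergraphs of bounded rank (see [CC]). Beideman, Chandrasekaran and Xu [BCX] gave a randomized algorithm for hypergraph $k$-cut with constant lower bounds on the weights of the parts.

### New results

Let $w:V\to\mathbb Z_{>0}$, let $s_1,\dots,s_k$ be positive integers, and put $h=\max_i s_i$. An ordered partition $\mathcal Z=(Z_1,\dots,Z_k)$ of $V$ is *feasible* if $w(Z_i)\ge s_i$ for all $i$. Its value is $f(\mathcal Z)=\sum_i f(Z_i)$. Submodular $k$-partition is the case $h=1$.

**Theorem 1.** There is a deterministic algorithm that finds a feasible partition of minimum value, or reports that none exists, using $n^{O(hk^7)}$ oracle calls and arithmetic operations. In particular, submodular $k$-partition is solvable in polynomial time for every fixed $k$.

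For example, consider a hypergraph with costs $c_e\ge0$, and let $p_e$ be the number of parts that meet the hyperedge $e$. For fixed $k$ and $h$, Theorem 1 minimizes each of the following objectives.

| Objective | Choice of $f(X)$ |
|---|---|
| Min-sum: $\sum_{e:\,p_e\ge2}c_ep_e$ | cost of the hyperedges meeting both $X$ and $V\setminus X$ |
| Connectivity: $\sum_e c_e(p_e-1)$ | cost of the hyperedges meeting $X$ |
| $k$-cut: $\sum_{e:\,p_e\ge2}c_e$ | minus the cost of the hyperedges contained in $X$ |

The first row settles min-sum hypergraph $k$-partition. The third gives a deterministic algorithm for the size-constrained problem of [BCX]. We have not tried to optimize the exponent.

Theorem 1 follows from a structure theorem. Put
$$g(X)=f(X)+f(V\setminus X)-f(V).$$
For disjoint $A,B\subseteq V$ and $\theta\in\mathbb R$, define
$$R(A,B,\theta)=\bigcup\{X: A\subseteq X\subseteq V\setminus B,\ g(X)\le\theta\}.$$

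**Theorem 2.** Suppose $k\ge2$ and a feasible partition exists. Then there are

- an optimal feasible partition $(Y_1,\dots,Y_k)$ and a nonempty set $J\subsetneq[k]$,
- sets $S_i\subseteq Y_i$ with $|S_i|\le 50hk^5$ for $i\in[k]$, and
- sets $T_j\subseteq V\setminus Y_j$ with $|T_j|\le4hk^3$, and numbers $\theta_j$, for $j\in J$,

such that, with $S=S_1\cup\dots\cup S_k$,
$$\bigcup_{j\in J}Y_j=\bigcup_{j\in J}R\bigl(S_j,\ (S\setminus S_j)\cup T_j,\ \theta_j\bigr).\tag{1}$$

**Proof of Theorem 1 from Theorem 2.** An element $v\notin B$ lies in $R(A,B,\theta)$ exactly when
$$\min\{g(X):A\cup\{v\}\subseteq X\subseteq V\setminus B\}\le\theta.$$
This minimum can be computed in strongly polynomial time by submodular function minimization [IFF, S]. So for fixed $A,B$ there are at most $n+1$ distinct sets $R(A,B,\theta)$, and we can list them in polynomial time.

If $k=1$, check whether $(V)$ is feasible. Otherwise, list all $n^{O(hk^6)}$ candidates for the pair $(J,U)$, where $U$ is the right side of (1). For each pair, recursively solve the problem on $U$ with bounds $(s_j)_{j\in J}$, and on $V\setminus U$ with the remaining bounds. Return the best feasible combination, if there is one.

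Restrictions of $f$ are submodular. By induction on $k$, the pair given by Theorem 2 yields an optimum. The recursion has depth at most $k-1$, which gives the stated bound. ∎

### Method and credit

Our argument resembles the key idea of [LSX]. When two partitions cannot be usefully uncrossed, they bring in an auxiliary minimizer from a restricted family. They then uncross all three objects while preserving the numbers of parts, and conclude that certain auxiliary sets lie inside single parts of the optimum.

We use many auxiliary objects at once, namely near-minimum cuts with prescribed terminals. We also keep track of the slack in each exchange. The exchanges split off some pieces and merge equally many times, as in the cross exchange of [HLMSX].

Guessing terminals and recursing goes back to [GH, KYN, CC]. Uncrossing cuts that have private terminals is borrowed from [CC]. Lemma 3 below is a submodular form of the isolating-cut argument of [DJPSY].

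In outline, we choose terminals in each optimal part so that adding one more raises the minimum cut value by at most $\delta$. If (1) fails, then along every edge of some spanning tree on $[k]$, many sets can be moved between parts at cost $O(\delta)$. Lemma 4 turns these sets into pieces lying in single parts. Lemma 5 then shows that, in the root part, a few terminals already force almost the whole cut value. This contradicts the choice of $\delta$.

## 2. Preliminaries

Subtracting a constant from $f$, assume $f(\varnothing)=0$. For pairwise disjoint $A,B,C$, write
$$f(A\mid B)=f(A\cup B)-f(B),\qquad I(A;B)=f(A)-f(A\mid B),$$
$$I(A;B\mid C)=f(A\mid C)-f(A\mid B\cup C)=I(A;B\cup C)-I(A;C).$$
Thus $I(A;B)$ is the cost of splitting $A\cup B$ into $A$ and $B$, and $g(X)=I(X;V\setminus X)$.

We use the following immediate consequences of submodularity.

- $f(A\mid B)$ is nonincreasing in $B$, and subadditive over disjoint unions in $A$.
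- $I(A;B)$ and $I(A;B\mid C)$ are nonnegative, symmetric in $A$ and $B$, and nondecreasing in each of $A$ and $B$.
- $g$ is symmetric and submodular. Hence it is *posimodular*: $g(X)+g(X')\ge g(X\setminus X')+g(X'\setminus X)$.

For disjoint $A_1,\dots,A_r$, telescoping gives
$$\sum_{a=1}^r f(A_a)-f\Bigl(\bigcup_{a=1}^r A_a\Bigr)=\sum_{a=2}^r I(A_a;A_1\cup\dots\cup A_{a-1}).\tag{2}$$

From now on $k\ge2$. A set is *large* if it has at least $h$ elements. A large set satisfies every lower bound $s_i$. A partition is *$\eta$-optimal* if it is feasible and its value exceeds the optimum by at most $\eta$. Put
$$m=4hk.$$

Given a partition $\mathcal Z$ and a set $P$, define
$$\rho(P)=\sum_i f(P\cap Z_i\mid Z_i\setminus P).$$
This is the amount saved by deleting $P$ from the parts of $\mathcal Z$. *Moving $X$ into $Z_j$* means replacing $Z_j$ by $Z_j\cup X$ and every other $Z_i$ by $Z_i\setminus X$.

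**Lemma 3.** Let $\mathcal Z$ be a partition, $X\subseteq V$, $P=X\setminus Z_j$, and $X\cap Z_j\subseteq E\subseteq Z_j$. Then
$$f(P\mid E)-\rho(P)\le g(X)-g(X\cap Z_j).$$
In particular, moving $X$ into $Z_j$ increases the value by at most $g(X)-g(X\cap Z_j)$.

*Proof.* We have
$$g(X)-g(X\cap Z_j)=f(P\mid X\cap Z_j)-f(P\mid V\setminus X).$$
The first term on the right is at least $f(P\mid E)$. Since $Z_i\setminus P\subseteq V\setminus X$ for $i\ne j$,
$$f(P\mid V\setminus X)\le\sum_{i\ne j}f(P\cap Z_i\mid V\setminus X)\le\rho(P).$$
This proves the inequality. For $E=Z_j$, its left side is exactly the change in value caused by the move. ∎

## 3. Finding pieces inside one part

The next lemma starts with many disjoint sets that can be moved cheaply into $Z_j$. It shows that, for many of them, the portion in a single part can be moved cheaply on its own.

**Lemma 4.** Let $\mathcal Z$ be $\eta$-optimal, let $j\ne p$, and let $E\subseteq Z_j$. Let $P^1,\dots,P^m$ be pairwise disjoint subsets of $V\setminus Z_j$, each meeting $Z_p$. Suppose that every union $P$ of some of them satisfies
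$$f(P\mid E)\le\rho(P)+\eta.\tag{3}$$
Then there are $2k-1$ pairwise disjoint large subsets of $Z_p\cap\bigcup_aP^a$ such that every union $B$ of some of them satisfies
$$I(B;Z_p\setminus B)\le I(B;E)+3\eta.$$

*Proof.* In this proof, $A_i$ denotes $A\cap Z_i$ for any set $A$.

*Step 1: two unions that meet the same parts.* For $L'\subseteq[k]\setminus\{j\}$, let $\Gamma(L')$ be the family of sets $P^a$ that meet some $Z_i$ with $i\in L'$. Choose an inclusion-maximal $L_0\subseteq[k]\setminus\{j\}$ with $|\Gamma(L_0)|\le2h|L_0|$. Such a set exists because the empty set qualifies. Discard the members of $\Gamma(L_0)$, and put
$$L=[k]\setminus(L_0\cup\{j\}),\qquad U=\bigcup_{i\in L}Z_i.$$
All undiscarded sets lie in $U$.

By maximality, $|\Gamma(L')\setminus\Gamma(L_0)|>2h|L'|$ for every nonempty $L'\subseteq L$. By Hall's theorem, we can assign to each $i\in L$ exactly $2h$ undiscarded sets meeting $Z_i$, with no set assigned twice. For each $i$, put $h$ of its sets into a union $Q$ and the other $h$ into a union $Q'$. Then $Q$ and $Q'$ are disjoint subsets of $U$, and $Q_i$ and $Q'_i$ are large for all $i\in L$.

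At most $2h(k-1)$ sets have been discarded or assigned. Call the others *free*. There are at least $h(2k-1)$ free sets. They lie in $U$ and meet $Z_p$, so $p\in L$.

*Step 2: an exchange.* For $A\subseteq U$, put
$$\Theta(A)=\sum_{i\in L}f(A_i)-f(Z_j\cup A).$$
Adding an element $v\in Z_i\setminus A$, with $i\in L$, changes $\Theta$ by $f(\{v\}\mid A_i)-f(\{v\}\mid Z_j\cup A)\ge0$. So $\Theta$ is nondecreasing.

Replace $Z_i$ by $Q_i$ for each $i\in L$, and replace $Z_j$ by $Z_j\cup(U\setminus Q)$. The resulting partition is feasible. Expanding the definitions shows that its value is
$$f(\mathcal Z)+f(Q\mid Z_j)-\rho(Q)+\Theta(Q)-\Theta(U\setminus Q).$$
This value is at least $f(\mathcal Z)-\eta$. Also, $f(Q\mid Z_j)\le f(Q\mid E)\le\rho(Q)+\eta$. Therefore
$$\Theta(U\setminus Q)\le\Theta(Q)+2\eta.$$
The same holds for $Q'$. By symmetry, assume $\Theta(Q')\le\Theta(Q)$.

Let $P$ be any union of free sets. Since $Q\cup P\subseteq U\setminus Q'$, we get $\Theta(Q\cup P)\le\Theta(Q)+2\eta$. Equivalently,
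$$\sum_{i\in L}f(P_i\mid Q_i)\le f(P\mid G)+2\eta,\qquad\text{where }G=Z_j\cup Q.\tag{4}$$

*Step 3: restricting to $Z_p$.* Put $B=P_p$. By monotonicity of $I(\,\cdot\,;G\setminus E\mid E)$, and then by (3) and (4),
$$
\begin{aligned}
f(B\mid E)-f(B\mid G)&\le f(P\mid E)-f(P\mid G)\\
&\le\sum_{i\in L}\bigl[f(P_i\mid Z_i\setminus P_i)-f(P_i\mid Q_i)\bigr]+3\eta\\
&\le f(B\mid Z_p\setminus B)-f(B\mid Q_p)+3\eta.
\end{aligned}
$$
The last step holds because $Q_i\subseteq Z_i\setminus P_i$, so every bracket is nonpositive.

Since $f(B\mid G)\le f(B\mid Q_p)$, it follows that
$$f(B\mid E)\le f(B\mid Z_p\setminus B)+3\eta.$$
This is the required inequality for $B$. Finally, form $2k-1$ disjoint groups of $h$ free sets each, and intersect the union of each group with $Z_p$. ∎

## 4. A spanning tree of cheap moves

**Lemma 5.** Let $\mathcal Z$ be $\xi$-optimal. Consider a tree on $[k]$ with root $\ell$ and parent map $\pi$. For each $j\ne\ell$, let $E_j\subseteq Z_j$, and let $\mathcal B_j$ be a family of $2k-1$ large subsets of $Z_{\pi(j)}$, called *pieces*. Assume:

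1. All pieces, over all families, are pairwise disjoint and are disjoint from all the sets $E_i$.
2. Every union $B$ of members of $\mathcal B_j$ satisfies $I(B;Z_{\pi(j)}\setminus B)\le I(B;E_j)+\xi$.

Then there is a set $S^\circ\subseteq Z_\ell$ with $|S^\circ|\le hk(k-1)$ such that
$$g(X)\ge g(Z_\ell)-4k^2\xi\qquad\text{whenever }S^\circ\subseteq X\subseteq Z_\ell.$$

*Proof.* For a subset $B$ of a part $Z_i$, write $\sigma(B)=I(B;Z_i\setminus B)$. Let $B^*$ be a piece minimizing $\sigma$ over all pieces, and put $\tau=\sigma(B^*)$. Remove $B^*$ from its family. Every family still has at least $2k-2\ge k$ members.

*Step 1: all pieces have nearly the same price.* Fix $j\ne\ell$. Split $B^*$ off from its part, and merge $Z_j\setminus B^*$ with $Z_{\pi(j)}\setminus B^*$. This gives $k$ parts. Every changed part contains a piece and is therefore large, so the partition is feasible. By $\xi$-optimality,
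$$I(Z_{\pi(j)}\setminus B^*;\,Z_j\setminus B^*)\le\tau+\xi.$$
By the two assumptions and monotonicity of $I$, this gives
$$\sigma(A)\le\tau+2\xi\qquad\text{for every union $A$ of members of }\mathcal B_j.\tag{5}$$
Assumption 2 and the minimality of $\tau$ give
$$I(B;E_j)\ge\tau-\xi\qquad\text{for every }B\in\mathcal B_j.\tag{6}$$

Put
$$W=V\setminus Z_\ell,\qquad \Delta=\sum_{j\ne\ell}f(Z_j)-f(W),\qquad\lambda=(k-1)\tau-\Delta.$$
Then $f(\mathcal Z)=f(V)+g(Z_\ell)+\Delta$. For $X\subseteq Z_\ell$, expanding the definitions gives
$$g(X)=g(Z_\ell)+\sigma(X)-I(Z_\ell\setminus X;W).\tag{7}$$

*Step 2: a lower bound from the tree.* Call $Q\subseteq Z_\ell$ *full* if it contains a member of $\mathcal B_j$ for every child $j$ of $\ell$.

Let $Q$ be full. Apply (2) to $Q$ followed by the sets $Z_j$, $j\ne\ell$, listing parents before children. The sets preceding $Z_j$ contain a member of $\mathcal B_j$, and $Z_j$ contains $E_j$. So by (6), each of the $k-1$ terms on the right of (2) is at least $\tau-\xi$. The left side equals $I(Q;W)+\Delta$. Hence
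$$I(Q;W)\ge\lambda-(k-1)\xi\qquad\text{for every full }Q.\tag{8}$$

*Step 3: bundles.* A *bundle* is a union $A$ of $k-1$ members of a single family $\mathcal B_j$, where $j$ is a child of $\ell$. Suppose $A'\subseteq A$ contains at least $h$ elements of each of these $k-1$ pieces.

The intersections of $A'$ with these pieces, together with $V\setminus A'$, form a partition into $k$ large sets. By (2) and (5), its value is at most
$$f(V)+g(A')+(k-2)(\tau+2\xi).$$
Its value is also at least $f(\mathcal Z)-\xi$. Therefore
$$g(A')\ge g(Z_\ell)+\tau-\lambda-(2k-3)\xi.\tag{9}$$

The set $Z_\ell\setminus A$ is full. So (7), (5) and (8) give
$$g(A)\le g(Z_\ell)+\tau-\lambda+(k+1)\xi.$$
Together with (9), this yields
$$g(A)-g(A')\le(3k-2)\xi.\tag{10}$$
Taking $A'=A$ in (9), and using (7) and (5), also yields
$$I(Z_\ell\setminus A;W)\le\lambda+(2k-1)\xi.\tag{11}$$

*Step 4: the terminals.* Choose one bundle $A_j$ from $\mathcal B_j$ for each child $j$ of $\ell$. Choose one more bundle $A_0$, disjoint from all of these. This is possible because each family has at least $2k-2$ members. There are at most $k$ chosen bundles. Let $S^\circ$ consist of $h$ elements from each of their pieces.

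Let $S^\circ\subseteq X\subseteq Z_\ell$. For a chosen bundle $A$, submodularity and (10) give
$$g(X\cup A)\le g(X)+g(A)-g(X\cap A)\le g(X)+(3k-2)\xi.$$
Adding the chosen bundles one at a time, we obtain a set $X'\subseteq Z_\ell$ that contains all of them and satisfies
$$g(X')\le g(X)+k(3k-2)\xi.$$

Let $Q$ be the union of the bundles $A_j$ over the children $j$ of $\ell$, and let $D=Z_\ell\setminus X'$. Then $Q$ is full, $Q\subseteq X'$, and $D\cup Q\subseteq Z_\ell\setminus A_0$. Using (8) and (11),
$$
\begin{aligned}
I(D;W)&\le I(D;Q)+I(D;W\mid Q)\\
&=I(D;Q)+I(D\cup Q;W)-I(Q;W)\\
&\le\sigma(X')+I(Z_\ell\setminus A_0;W)-I(Q;W)\\
&\le\sigma(X')+(3k-2)\xi.
\end{aligned}
$$
By (7), $g(X')\ge g(Z_\ell)-(3k-2)\xi$. Hence
$$g(X)\ge g(Z_\ell)-(k+1)(3k-2)\xi\ge g(Z_\ell)-4k^2\xi.\qquad∎$$

## 5. Proof of Theorem 2

Let $\mathcal Y=(Y_1,\dots,Y_k)$ be an optimal feasible partition with $|Y_1|$ as large as possible. For each $j$, fix $O_j\subseteq Y_j$ with $|O_j|\le h$ and $w(O_j)\ge s_j$. Put $N=50hk^5$.

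### 5.1 Choosing the terminals

For $A\subseteq Y_j$ and integers $t$ with $h\le t\le N$, define
$$\kappa_j(A)=\min\{g(X):A\subseteq X\subseteq Y_j\},$$
$$K_j(t)=\max\{\kappa_j(A):O_j\subseteq A\subseteq Y_j,\ |A|\le t\}.$$
Let
$$\delta_j=\min_{h\le t<N}\bigl(K_j(t+1)-K_j(t)\bigr)\ge0,\qquad\delta=\max_j\delta_j.$$
Choose $\ell$ with $\delta_\ell=\delta$, taking $\ell=k$ if $\delta=0$. Summing increments gives
$$K_\ell(N)-K_\ell(hk^2)\ge(N-hk^2)\delta.\tag{12}$$

Let $S_\ell$ attain the maximum defining $K_\ell(N)$. For $j\ne\ell$, take $t$ attaining the minimum defining $\delta_j$, and let $S_j$ attain $K_j(t)$. Then, for $j\ne\ell$,
$$\kappa_j(S_j\cup\{v\})\le K_j(t+1)\le\kappa_j(S_j)+\delta\qquad\text{for all }v\in Y_j.\tag{13}$$

Put $S=\bigcup_jS_j$. Call $X\subseteq V$ a *$j$-set* if $X\cap S=S_j$, and define its *excess* by
$$e_j(X)=g(X)-\kappa_j(S_j).$$
Moving a $j$-set $X$ into $Y_j$ preserves feasibility, since each part keeps its set $O_i$. So Lemma 3 and the optimality of $\mathcal Y$ give
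$$g(X)\ge g(X\cap Y_j)\ge\kappa_j(S_j).\tag{14}$$
Thus **every excess is nonnegative**.

Unions and intersections of $j$-sets are $j$-sets. If $X$ is a $j$-set and $X''$ is an $i$-set with $i\ne j$, then $X\setminus X''$ is a $j$-set and $X''\setminus X$ is an $i$-set. So for $j$-sets $X,X'$ and such an $X''$, submodularity and posimodularity give
$$e_j(X\cup X')\le e_j(X)+e_j(X'),\qquad e_j(X\setminus X'')\le e_j(X)+e_i(X'').\tag{15}$$

Call a $j$-set *cheap* if its excess is at most $\delta$. By (13), for $j\ne\ell$, every element of $Y_j$ lies in a cheap $j$-set contained in $Y_j$.

### 5.2 A digraph on the parts

For $j\ne\ell$ and $i\ne j$, a *$(j,i)$-blocker* is a subset of $V\setminus Y_j$ that intersects every cheap $j$-set meeting $Y_i$. Draw an arc $j\to i$ if there is no $(j,i)$-blocker of size at most $km$. Let $J\subseteq[k]\setminus\{\ell\}$ be the set of vertices with no directed path to $\ell$.

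Suppose $J\ne\varnothing$. No arc leaves $J$. For $j\in J$, let $T_j$ be the union, over all $i\notin J$, of a $(j,i)$-blocker of size at most $km$. Then $|T_j|\le k^2m=4hk^3$. Put $\theta_j=\kappa_j(S_j)+\delta$.

The set $R(S_j,(S\setminus S_j)\cup T_j,\theta_j)$ is the union of the cheap $j$-sets that avoid $T_j$. It contains $Y_j$, and it is disjoint from every $Y_i$ with $i\notin J$. This proves (1).

It remains to show that $J\ne\varnothing$.

First let $\delta=0$, so that $\ell\ne1$. For a cheap $1$-set $X$, equality holds throughout (14). By Lemma 3, moving $X$ into $Y_1$ gives an optimal partition. The maximality of $|Y_1|$ forces $X\subseteq Y_1$. So no arc leaves vertex $1$, and $1\in J$.

From now on assume $\delta>0$, and suppose for a contradiction that $J=\varnothing$. Then there is a tree on $[k]$ with root $\ell$ and parent map $\pi$ such that $j\to\pi(j)$ is an arc for every $j\ne\ell$.

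### 5.3 Disjoint sunflowers

Process the vertices $j\ne\ell$ in an order in which parents precede children. For each $j$, we choose cheap $j$-sets $X_j^1,\dots,X_j^m$ and *marks* $t_j^1,\dots,t_j^m\in Y_{\pi(j)}$ such that:

- $t_j^a\in X_j^b$ if and only if $a=b$;
- each $X_j^a$ avoids all marks of earlier vertices.

To see that this is possible, let $F$ be the set of earlier marks. Then $|F|\le(k-2)m$. Also $F\cap Y_j=\varnothing$, because no child of $j$ has been processed.

Let $\mathcal H$ be the family of cheap $j$-sets that meet $Y_{\pi(j)}$ and avoid $F$. Take an inclusion-minimal $T\subseteq Y_{\pi(j)}$ that meets every member of $\mathcal H$. Then $F\cup T$ is a $(j,\pi(j))$-blocker, so $|T|>km-|F|\ge m$. By minimality, for every $t\in T$ some member of $\mathcal H$ meets $T$ exactly in $\{t\}$. Choose $m$ elements of $T$ and the corresponding sets.

Let $U_j=\bigcup_aX_j^a$, and let $D_j$ be the set of elements lying in at least two of the sets $X_j^a$. For $1\le r\le m$, the elements lying in at least $r$ of these sets form a $j$-set $\Lambda_r$. Repeatedly replacing two incomparable sets by their union and intersection gives the standard inequality
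$$\sum_{r=1}^m g(\Lambda_r)\le\sum_{a=1}^m g(X_j^a).$$
Since excesses are nonnegative, $U_j=\Lambda_1$ and $D_j=\Lambda_2$ satisfy
$$e_j(U_j)\le m\delta,\qquad e_j(D_j)\le m\delta.\tag{16}$$

Let $H_j$ be the union of the sets $U_i$ over all $i$ processed after $j$. Define the *core* and the *petals* of $j$ by
$$C_j=D_j\setminus H_j,\qquad P_j^a=X_j^a\setminus(D_j\cup H_j).$$
All cores and petals, over all $j\ne\ell$, are pairwise disjoint. Moreover $t_j^a\in P_j^a$, because later sets avoid earlier marks.

For any $\alpha\subseteq[m]$, including $\alpha=\varnothing$,
$$C_j\cup\bigcup_{a\in\alpha}P_j^a=\Bigl(D_j\cup\bigcup_{a\in\alpha}X_j^a\Bigr)\setminus H_j.$$
This is a $j$-set. By (15) and (16),
$$e_j\Bigl(C_j\cup\bigcup_{a\in\alpha}P_j^a\Bigr)\le m\delta+m\delta+(k-2)m\delta=km\delta.\tag{17}$$

### 5.4 Moving the cores

Start from $\mathcal Y$, and for each $j\ne\ell$ in turn, move $C_j$ into the $j$th part. Throughout, the $i$th part is an $i$-set for every $i$, so the partition stays feasible.

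The intersection of $C_j$ with the current $j$th part is a $j$-set, so it has nonnegative excess. By Lemma 3 and (17), each move therefore increases the value by at most $km\delta$. The final partition $\mathcal Z$ is thus $\eta$-optimal, where
$$\eta=k^2m\delta=4hk^3\delta.$$

The cores are disjoint and contain no marks, and nothing is moved into the $\ell$th part. Hence
$$C_j\subseteq Z_j,\qquad t_j^a\in Z_{\pi(j)},\qquad S_\ell\subseteq Z_\ell\subseteq Y_\ell.$$
In particular,
$$g(Z_\ell)\ge\kappa_\ell(S_\ell)=K_\ell(N).\tag{18}$$

For $j\ne\ell$, put
$$E_j=Z_j\cap\Bigl(C_j\cup\bigcup_{a=1}^mP_j^a\Bigr).$$
The sets $P_j^a\setminus Z_j$, for $a\in[m]$, are pairwise disjoint, and each meets $Z_{\pi(j)}$.

Let $P$ be the union of these sets over $a\in\alpha$, and let $X=C_j\cup\bigcup_{a\in\alpha}P_j^a$. Then $P=X\setminus Z_j$, and $X\cap Z_j$ is a $j$-set contained in $E_j$. With $\rho$ taken with respect to $\mathcal Z$, Lemma 3 and (17) give
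$$f(P\mid E_j)-\rho(P)\le e_j(X)-e_j(X\cap Z_j)\le\eta.$$

So Lemma 4 applies with $p=\pi(j)$ and $E=E_j$. It yields a family $\mathcal B_j$ of $2k-1$ disjoint large subsets of $Z_{\pi(j)}\cap\bigcup_aP_j^a$.

These families satisfy the hypotheses of Lemma 5 with $\xi=3\eta$. Assumption 2 is the conclusion of Lemma 4. Assumption 1 holds because the cores and petals of different vertices are disjoint, and because $E_j\subseteq Z_j$ while the members of $\mathcal B_j$ lie in $Z_{\pi(j)}$. Let $S^\circ\subseteq Z_\ell$ be the set given by Lemma 5.

### 5.5 The contradiction

Let $O_\ell\cup S^\circ\subseteq X\subseteq Y_\ell$. Moving $X$ into $Z_\ell$ preserves feasibility, since $X$ avoids $O_i$ for all $i\ne\ell$. By Lemma 3 and $\eta$-optimality, and then by Lemma 5,
$$g(X)\ge g(X\cap Z_\ell)-\eta\ge g(Z_\ell)-(12k^2+1)\eta.$$
Since $|O_\ell\cup S^\circ|\le h+hk(k-1)\le hk^2$, this and (18) give
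$$K_\ell(hk^2)\ge\kappa_\ell(O_\ell\cup S^\circ)\ge K_\ell(N)-(48k^5+4k^3)h\delta.$$

Comparing with (12) and dividing by $h\delta>0$, we obtain
$$50k^5-k^2\le48k^5+4k^3.$$
This is false for every $k\ge2$. Hence $J\ne\varnothing$, which completes the proof of Theorem 2, and with it Theorem 1. ∎
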